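# Entire Ginzburg–Landau minimizers in $\mathbb R^3$ are straight vortex lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Sandier and Shafrir that every nonconstant entire minimizer $u:\mathbb R^3\to\mathbb C$ of the Ginzburg–Landau energy is a straight vortex of degree one. No bound on the energy is assumed. In every dimension we prove the same conclusion for minimizers whose density at infinity is close to one, which is a codimension-two analogue of Savin's theorem. As a consequence, the interior vortex lines of three-dimensional minimizers are smooth curves that never branch or cross.

## 1. Introduction

For $u:\mathbb R^n\to\mathbb C$ let
$$W(u)=\tfrac14(1-|u|^2)^2,\qquad e(u)=\tfrac12|\nabla u|^2+W(u),\qquad E(u;\Omega)=\int_\Omega e(u).$$
A *solution* is a solution of $-\Delta u=(1-|u|^2)u$. A *minimizer* is a solution whose energy cannot be lowered by a compactly supported perturbation. We write $e_\varepsilon$ and $E_\varepsilon$ when $W$ is replaced by $\varepsilon^{-2}W$.

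Put $m=n-2$ and $y=(x,z)\in\mathbb R^2\times\mathbb R^m$, and let $\omega_m$ be the volume of the unit ball of $\mathbb R^m$. Let $V(x)=f(|x|)e^{i\theta}$ be the planar degree-one vortex. A *straight vortex* is $e^{i\alpha}V(x)$ composed with an isometry of $\mathbb R^n$.

The asymptotic theory of three-dimensional minimizers [LR1, S3, BBM, DS] shows that energy concentrates near curves. It does not show that the zero set is itself a curve. Dos Santos [DS], for instance, expects the defect set to be a union of "thin wires", but proves only concentration of energy. At the scale of the vortex core, this question becomes the classification of entire minimizers.

**Previous results.**

* For $n=2$ the nonconstant minimizers are the degree-one vortices (Mironescu [M], Sandier [S2]). Liu and Zhao [LZ] recently extended this to stable planar solutions with $|u|\to1$.
* For $n=3$, Sandier and Shafrir [SS] conjectured that straight vortices are the only nonconstant minimizers. They proved that a minimizer with $\liminf E(u;B_R)/(R\log R)<2\pi$ is constant.
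* Pigati and Stern [PS] proved the corresponding sharp gap for solutions in all dimensions. Farina [F] proved that minimizers in $\mathbb R^3$ and $\mathbb R^4$ with $|u|\to1$ are constant.
* Some hypothesis such as minimality is needed, since $\mathbb R^3$ carries helical [DDMR] and saddle [CP] solutions.
* Rigidity of density-one minimizers is known for the Allen–Cahn energy (Savin [Sav]) and for the self-dual abelian Higgs model (De Philippis, Halavati and Pigati [DHP]). In both models the energy decays exponentially away from the defect. Here it is spread over all scales.

To my knowledge, nonconstant minimizers had not been classified for any $n\ge3$, even assuming the energy growth of a single vortex.

**Theorem 1.** *Every nonconstant minimizer $u:\mathbb R^3\to\mathbb C$ is a straight vortex.*

**Theorem 2.** *For $n\ge3$ there is $\delta_n>0$ such that every nonconstant minimizer on $\mathbb R^n$ with*
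$$\liminf_{R\to\infty}\frac{E(u;B_R)}{\pi\omega_mR^m\log R}<1+\delta_n\tag{1}$$
*is a straight vortex.*

Without minimality we obtain uniqueness of the blow-down, with a rate. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Theorem 3.** *Let $u$ be a nonconstant solution on $\mathbb R^n$ satisfying (1). After an isometry and a constant change of phase, there is a smooth Lipschitz map $c:\mathbb R^m\to\mathbb R^2$ such that, with $\rho=|x-c(z)|$ and for every $\sigma>0$,*
$$\begin{gathered}|c(z)-c(z')|\le C_\sigma\langle z-z'\rangle^\sigma,\qquad |u-V(x-c(z))|\le C_\sigma\langle\rho\rangle^{\sigma-1},\\ |\nabla u-(\nabla V)(x-c(z))|+(1-|u|^2)+\big|\nabla|u|^2\big|\le C_\sigma\langle\rho\rangle^{\sigma-2}.\end{gathered}\tag{2}$$

**Corollary 4.** *For every $\delta>0$ there is $K$ with the following property. If $u_\varepsilon$ minimizes $E_\varepsilon$ in $B_R(p)\subset\mathbb R^3$ and $R\ge K\varepsilon$, then $u_\varepsilon(p+\varepsilon\,\cdot)$ is $\delta$-close in $C^2(B_{1/\delta})$ to a unimodular constant or to a straight vortex. The same holds in $\mathbb R^n$ if $E_\varepsilon(u_\varepsilon;B_R(p))\le(1+\delta_n/3)\pi\omega_mR^m\log(R/\varepsilon)$.*

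Thus, for any three-dimensional domain and any boundary data, $0$ is a regular value of a minimizer outside a boundary layer of width $O(\varepsilon)$. There the zero set is a smooth embedded one-manifold, around which the degree is $\pm1$. By rescaling, this also gives the thin wires expected in [DS], outside an $O(\varepsilon)$ neighbourhood of the boundary and of the discontinuity of the pinning term.

Section 3 shows that every minimizer in $\mathbb R^3$ satisfies (1). Section 4 proves Theorem 3, and Section 5 deduces the other results.

## 2. Preliminaries

Let $S=\{|u|\le\frac12\}$ and $d_S=\operatorname{dist}(\cdot,S)$. Off $S$ we write locally $u=|u|e^{i\varphi}$. Set
$$\Theta(p,r)=r^{-m}E(u;B_r(p)),\qquad T=e(u)I-\nabla u\otimes\nabla u,\qquad j(u)=u\times du.$$
Constants in $\lesssim$ may depend on $n$, on $u$, on fixed cutoffs and on a small exponent $\sigma>0$. We use the following known facts.

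**(F1)** Solutions obey universal interior bounds on all derivatives, and entire solutions have $|u|\le1$. Moreover $\operatorname{div}T=0$, $\operatorname{div}j(u)=0$, and
$$r\partial_r\Theta=r^{1-m}\int_{\partial B_r}|u_r|^2+2r^{-m}\int_{B_r}W.$$

**(F2)** Clearing-out [LR2, BBO]: if $p\in S$ and $r\ge1$, then $\Theta(p,r)\ge c\log r$.

**(F3)** [PS, Theorem 1.1, Corollary 1.5 and §2.1]. Let $u_\varepsilon$, $\varepsilon\to0$, be critical points of $E_\varepsilon$ for which the measures $e_\varepsilon(u_\varepsilon)\,dy/(\pi|\log\varepsilon|)$ are locally bounded. Along a subsequence these measures converge to $\mu=\|\mathbf V\|+F\,dy$. Here $\mathbf V$ is a stationary rectifiable $m$-varifold with density in $\{1\}\cup[2,\infty)$ a.e., and $F$ is locally the squared norm of a harmonic form. The measures $\varepsilon^{-2}W(u_\varepsilon)\,dy$ are locally bounded, and $\{|u_\varepsilon|\le\frac12\}\to\operatorname{spt}\mathbf V$ locally in the Hausdorff sense.

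**(F4)** [M]. $V$ is a minimizer in $\mathbb R^2$. Every planar solution of degree one with $\int W<\infty$ has the form $e^{i\alpha}V(\cdot-b)$. We also use the classical bounds $1-f(r)=O(r^{-2})$ and $f'(r)=O(r^{-3})$.

In the next two lemmas, $u$ is an entire solution with
$$\Theta(p,r)\lesssim\log^2(2+r)\quad\text{for all }p,r.\tag{3}$$

**Lemma 5.** *If $S=\emptyset$, then $u$ is constant. Otherwise, where $d_S\ge1$,*
$$|\nabla\varphi|\lesssim d_S^{\sigma-1},\qquad 1-|u|+\big|\nabla|u|\big|\lesssim d_S^{\sigma-2},\qquad T=\tfrac12|\nabla\varphi|^2I-\nabla\varphi\otimes\nabla\varphi+O(d_S^{-3}).$$

*Proof.* On a large ball $B_r(y)$ disjoint from $S$,
$$\operatorname{div}(|u|^2\nabla\varphi)=0,\qquad \big(-\Delta+|u|(1+|u|)\big)(1-|u|)=|u||\nabla\varphi|^2.$$
De Giorgi's estimate and (3) give $\operatorname{osc}_{B_1(y)}\varphi\lesssim r^{-\alpha}\log r$ for some $\alpha>0$. Schauder's estimate gives the same bound for $|\nabla\varphi(y)|$. The maximum principle and the gradient estimate for the second equation then bound $1-|u|+|\nabla|u||$ at $y$ by $Cr^{-2\alpha}\log^2r$.

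This proves the first claim, and shows that $|u|\to1$ uniformly as $d_S\to\infty$. For coefficients uniformly close to $1$, the Hölder estimate holds with any prescribed $\alpha<1$. Repeating the argument with such an $\alpha$ proves the lemma. ∎

The next lemma uses the Hodge decomposition of the current, as in [BBO].

**Lemma 6.** *Let $y=(x,z)$ with $|x|\ge3$, and let $\Lambda\ge10|x|$. Suppose that*
$$|x'|\le\tfrac1{10}|y-y'|\quad\text{for all }y'=(x',z')\in S\cap B_\Lambda(y).$$
*Let $\kappa$ be the degree of $u$ on the circle $\{|x'|=|x|,\ z'=z\}$. Then*
$$|\nabla\varphi-\kappa\nabla\theta|(y)\lesssim\int_{S\cap B_\Lambda(y)}\frac{|x'|\,dy'}{|y-y'|^n}+\frac{\log^2|x|}{|x|^2}+\int_\Lambda^\infty\frac{|S\cap B_s(y)|}{s^n}\,ds.$$

*Proof.* The hypothesis gives $d_S(y)\ge\frac{10}{11}|x|$. Let $v=\chi(|u|)u$ be smooth and equal to $u/|u|$ off $S$. The closed two-form $\omega=dj(v)$ is bounded and supported in $S$. The form $q=j(v)-j(u)$ is Lipschitz, and $|q|\lesssim(1-|u|)|\nabla u|\lesssim e(u)$.

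With $\mathcal G$ the Newtonian kernel,
$$j(v)=d^*\mathcal G*\omega+dd^*\mathcal G*q.$$
Indeed, cutting off at radius $s$ produces errors $O(s^{-n}\int_{B_{2s}}|\nabla u|)$, which tend to zero by (3).

In the second term, the region outside $B_{|x|/2}(y)$ contributes $O(|x|^{-2}\log^2|x|)$, by (3) and dyadic summation. Inside this ball $|q|\lesssim|x|^{-5/2}$. Using the Lipschitz bound on $B_{|x|^{-3}}(y)$, the singular integral over this ball is therefore $O(|x|^{-5/2}\log|x|)$.

Each component of the first term is $\int\omega\wedge\xi$, where $\xi$ is an $m$-form with $|\nabla^k\xi|\lesssim|y-y'|^{1-n-k}$. The same component of $\nabla\theta(y)$ is $2\pi\int_P\xi$, where $P=\{x'=0\}$.

By Stokes' theorem, the flux of $\omega$ through each slice $B_\Lambda(y)\cap\{z'=\text{const}\}$ with $|z'-z|\le\Lambda/2$ is $2\pi\kappa$. In particular $|\kappa|\Lambda^m\lesssim|S\cap B_\Lambda(y)|$. So cutting $\xi$ off to $B_{\Lambda/4}(y)$ changes $\int\omega\wedge\xi$ and $\kappa\int_P\xi$ by at most a multiple of the last term in the lemma.

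Let $\Pi$ be the projection onto $P$. For $y'\in S\cap B_\Lambda(y)$, the segment $[y',\Pi y']$ stays at distance at least $0.9|y-y'|$ from $y$. The homotopy formula along these segments gives $\xi-\Pi^*\xi=d(I\xi)+I(d\xi)$, with $|I(d\xi)|\lesssim|x'||y-y'|^{-n}$. Integrate against $\omega$ over $B_\Lambda(y)$. The exact term drops out, since $d\omega=0$ and $I\xi$ vanishes near the points of $S$ with $|y-y'|\ge\Lambda/2$. Finally $\int_{B_\Lambda(y)}\omega\wedge\Pi^*\xi=2\pi\kappa\int_P\xi$. ∎

## 3. Minimizers in $\mathbb R^3$ have density one

In this section $u$ is a nonconstant minimizer in $\mathbb R^3$. Put $R=e^t$ and $\varepsilon=1/R$, and define
$$\Theta(t)=\frac{E(u;B_R)}R,\qquad N(t)=\frac{\Theta(t)}t,\qquad \Gamma(t)=\dot\Theta(t)+\int_{\partial B_R}W.$$
Then $\int_{\partial B_R}e(u)=\Theta+\dot\Theta$ and $\int_{\partial B_R}|u_r|^2\le\Gamma$.

For $g\in H^1(\mathbb S^2;\mathbb C)$ let $G(g)=\int_{\mathbb S^2}e_\varepsilon(g)$, and let $\operatorname{Ext}(g)$ be the least $E_\varepsilon$-energy of an extension of $g$ to $B_1$. Minimality says that $\Theta(t)=\operatorname{Ext}(u(R\,\cdot))$. The homogeneous extension shows that $\operatorname{Ext}\le G$.

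### 3.1 An a priori bound

**Lemma 7.** *If $t\ge3$, $|g|,|g'|\le1$ and $4\varepsilon\le s\le\frac12$, then*
$$\operatorname{Ext}(g)\le Ct\big(|g|_{H^{1/2}}^2+\varepsilon G(g)+\varepsilon\big),\tag{4}$$
$$\operatorname{Ext}(g)\le\operatorname{Ext}(g')+Ct\big(sG(g)+sG(g')+s^{-1}\|g-g'\|_2^2+\varepsilon\big).\tag{5}$$

*Proof.* We use the projection argument of [HKL]; compare [BBM]. For $|a|<\frac14$ and $|w|\le1$, let $\Pi_a(w)$ be $\min(1,|w-a|/\varepsilon^2)$ times the point where the ray from $a$ through $w$ meets $\mathbb S^1$. Then
$$|D\Pi_a|\lesssim(\varepsilon^2+|w-a|)^{-1},\qquad|\Pi_a(w)-w|\lesssim1-|w|.$$
If $|U|\le1$, the average over $a$ of $E_\varepsilon(\Pi_aU)$ is at most $Ct\int|\nabla U|^2+C\varepsilon^2$. A boundary value $g$ of $U$ is restored by compressing radially and interpolating linearly between $\Pi_ag$ and $g$ in a layer of width $\varepsilon$. On average this layer costs at most $Ct\varepsilon G(g)$.

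For (4), take $U$ to be the harmonic extension of $g$. For (5), take $U$ to be the linear interpolation between $g'$ and $g$ in $B_1\setminus B_{1-s}$, and fill $B_{1-s}$ with the rescaled minimizer for $g'$. ∎

Apply (4) to $g=u(p+R\,\cdot)$. We have $|g|^2_{H^{1/2}}\lesssim G(g)^{1/2}$ and $G(g)\lesssim\varepsilon^{-2}$. So $Y(R)=R+E(u;B_R(p))$ satisfies $Y\lesssim R\log R\,\sqrt{Y'}$. Integrating $Y'/Y^2\gtrsim(R\log R)^{-2}$ from $R$ to $\infty$ gives $Y\lesssim R\log^2R$.

Thus **(3) holds**. Lemma 5 and (F2) now give $c\le N(t)\le Ct$ for large $t$.

### 3.2 Spheres on which $u$ is almost conical

For a unit vector $\nu$, let $s_\nu(y)$ be the sine of the angle between $y$ and $\nu$. Put $M_\nu(t)=\int_{\partial B_R}s_\nu^2\,e(u)$.

**Proposition 8.** *Fix $K$. If $t$ is large and $\Gamma(t)\le KN(t)$, there are a unit vector $\nu$ and an integer $k\ge0$ such that*
$$N(t)+|\Theta(t)-2\pi kt|+M_\nu(t)\le t^{1/100}.$$
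*Moreover, if all zeros of $u$ on $\partial B_R$ lie within angle $\frac1{10}$ of some axis, then $u$ has degree $\pm k$ on the corresponding equator.*

*Proof.* **Step 0: vortex discs.** Let $g_0=u(R\,\cdot)$ and $g=g_0/\max(|g_0|,1-1/t)$. Then $e_\varepsilon(g)\le(1+C/t)e_\varepsilon(g_0)$ and $\|g-g_0\|_2^2\lesssim\varepsilon^2N$. Using (5) with $s=4\varepsilon$, we obtain
$$\Theta-1\le\operatorname{Ext}(g)\le G(g)\le\Theta+CN,\qquad\varepsilon^{-2}\int W(g)\lesssim N.\tag{6}$$

Since $|\nabla g_0|\lesssim1/\varepsilon$, each point where $|g|<1$ is the centre of a disc of radius $c\varepsilon/t$ on which $\varepsilon^{-2}\int W(g_0)\gtrsim t^{-4}$. So $\{|g|<1\}$ is covered by $Ct^5$ discs of radius $\varepsilon$.

Let $r=t^{-A}$, with $A$ a large absolute constant. In what follows, the exponent in $t^C$ never depends on $A$. We apply the ball construction [J, S1], which works unchanged on the sphere because a geodesic circle of radius $s$ has length at most $2\pi s$. It grows and merges these discs into disjoint discs $B_i$ of total radius at most $r$, whose degrees $d_i$ satisfy
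$$\int_{B_i}e_\varepsilon(g)\ge\pi|d_i|(t-C\log t).\tag{7}$$
We have $\sum d_i=0$ and $2k:=\sum|d_i|\lesssim N$. In each $B_i$ with $d_i\neq0$ choose a zero of $g$ and list it $|d_i|$ times. This gives positive points $p_1,\dots,p_k$ and negative points $n_1,\dots,n_k$.

Increase every radius by $2r$ and merge again. We obtain disjoint discs of total radius $O(t^5r)$; call their union $\mathcal B'$. Put
$$G_o=\int_{\mathbb S^2\setminus\mathcal B'}|\nabla g|^2,\qquad Z=G_o+N^2\log t.$$
By Hölder's inequality, $\|\nabla g\|_{7/5}\lesssim1+G_o^{1/2}$.

**Step 1: a lower bound for $G_o$.** Since $|g|\le1$, the Gagliardo formula gives
$$|g|_{H^{1/2}}^2\lesssim\int_0^\infty\min\big(1,s\|\nabla g\|_{7/5}\big)^{7/5}\frac{ds}{s^2}\lesssim\|\nabla g\|_{7/5}.$$
By (4) and (6),
$$N^2\lesssim1+G_o.\tag{8}$$

**Step 2: comparison with a minimal connection** (in the sense of [BCL]). Order the points so that $L=\sum|p_j-n_j|$ is minimal. We claim that
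$$\operatorname{Ext}(g)\le\pi tL+CZ.\tag{9}$$

Let $L_j$ be the line through $p_j$ and $n_j$. Let $\theta_j$ be the angle around it, oriented so that $e^{i\theta_j}|_{\mathbb S^2}$ has degree $+1$ at $p_j$. For any line, the points of $\mathbb S^2$ within distance $s$ of it have area $O(s^{3/2})$. Hence $\|\nabla\theta_j\|_{L^p(\mathbb S^2)}\le C_p$ for $p<\frac32$.

Off the discs $B_i$, the map $g\prod e^{-i\theta_j}$ is unimodular, and it has degree zero around each disc. So it equals $e^{i\psi}$ there. In each disc of $\mathcal B'$, redefine $\psi$ by cutting it off, across the outer annulus of width $r$, to its mean on that annulus. By the Poincaré and Hölder inequalities, the new gradient has $L^{7/5}(\mathcal B')$ norm at most $t^Cr^c$. Thus
$$\|\nabla\psi\|_{7/5}^2\lesssim G_o+N^2,\qquad g=e^{i\psi}\prod e^{i\theta_j}\ \text{ off }\mathcal B'.$$

Let $\Psi(y)$ be the harmonic extension of $\psi$ evaluated at $(1-r)y$. Since $W^{1,7/5}(\mathbb S^2)\subset H^{4/7}(\mathbb S^2)$,
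$$\int_{B_1}|\nabla\Psi|^2\lesssim Z,\qquad\int_{\mathbb S^2}|\Psi-\psi|^2\le t^Cr^{8/7},\qquad\int_{\mathbb S^2}|\nabla\Psi|^2\le t^Cr^{-6/7}.$$

Put $\rho_j=\operatorname{dist}(\cdot,L_j)$ and $w_j=\min(1,\rho_j/\varepsilon)e^{i\theta_j}$. To separate lines that may coincide, let $b_j$ be independent uniform random points of the ball $B_r\subset\mathbb R^3$. Define
$$\tilde w_j=w_j(\cdot-b_j),\qquad U=e^{i\Psi}\prod\tilde w_j .$$
Direct integration gives the pointwise bounds
$$\mathbb E|\nabla\tilde w_j|\lesssim\frac1{r+\rho_j},\qquad\mathbb E\,e_\varepsilon(\tilde w_j)\lesssim\frac t{(r+\rho_j)^2},\qquad\mathbb E|\tilde w_j-e^{i\theta_j}|^2\lesssim\frac{r^2}{(r+\rho_j)^2}.$$
A line parallel to $L_j$ at distance $s$ meets $B_1$ in length at most $|p_j-n_j|+C\sqrt s$. Therefore
$$\tfrac12\int_{B_1}|\nabla\tilde w_j|^2\le\pi t\big(|p_j-n_j|+C\sqrt r\big)+C.$$

By independence and the first pointwise bound, the remaining terms of $\int|\nabla U|^2$ have expectation $O(Z+k^2\log\frac1r)=O(Z)$. The potential energy is $O(k^2)$. So $\mathbb E\,E_\varepsilon(U)\le\pi tL+CZ$.

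By the other two pointwise bounds, the trace $g'$ of $U$ satisfies $\mathbb E\,G(g')\le t^Cr^{-6/7}$ and $\mathbb E\|g-g'\|_2^2\le t^Cr^{8/7}$. With $s=r$, the expected error in (5) is at most $t^Cr^{1/7}\le1$. This proves (9).

**Step 3: concentration near an axis.** By (6), (7) and (9), we have $|\Theta-2\pi kt|\lesssim Z$, and both of the nonnegative quantities
$$t(2k-L),\qquad G(g)-2\pi k(t-C\log t)$$
are $O(Z)$. Since $L$ is at most the average over all pairings,
$$2k-L\ge\frac1k\sum_{i,j}(2-|p_i-n_j|)\ge\frac1{4k}\sum_{i,j}|p_i+n_j|^2.$$
Let $\nu$ be the point $p_i$ that minimizes $\sum_j|p_i+n_j|^2$; if $k=0$, take any $\nu$. The triangle inequality gives
$$t\sum_j\big(|p_j-\nu|^2+|n_j+\nu|^2\big)\lesssim Z.\tag{10}$$
All but $O(Z)$ of the energy of $g$ is accounted for by (7). Hence
$$\int s_\nu^2\,e_\varepsilon(g)\lesssim Z.\tag{11}$$
The function $(1+C/t)e_\varepsilon(g_0)-e_\varepsilon(g)$ is nonnegative with integral $O(N)$, and the radial energy is $O(N)$. So also $M_\nu(t)\lesssim Z$.

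**Step 4: a quasiconformal competitor.** Use a stereographic coordinate $\zeta$ in which $\pm\nu$ become $0$ and $\infty$. Let $H=g_\zeta\cdot g_\zeta$ be the Hopf differential of $g$, viewed as a map into $\mathbb R^2$. Off $\mathcal B'$ we have $|g|=1$, so $4|H|=|\nabla g|^2$ there. Choose a smooth $\mu$ with $|\mu|\le1$, supported away from $\mathcal B'\cup\{0,\infty\}$, such that $4\operatorname{Re}\int\mu H\ge\frac12G_o$.

For complex $|\lambda|<1$, let $F_\lambda$ be the quasiconformal map with Beltrami coefficient $\lambda\mu$ that fixes $0,1,\infty$. It is a diffeomorphism, jointly smooth in $(\lambda,\zeta)$ and holomorphic in $\lambda$ [AB, ES]. Normalized $Q$-quasiconformal maps of the sphere form a compact family and are uniformly Hölder with exponent $1/Q$ [LV]. We need two consequences. It suffices to check them for $|\zeta|\le1$, since we may conjugate by $1/\zeta$.

* For $|\lambda|$ small in terms of $\sigma$, we have $|F_\lambda(\zeta)|\lesssim|\zeta|^{1-\sigma}$. By Cauchy's estimate in $\lambda$, the spherical speed satisfies $|\partial_\lambda F_\lambda|\lesssim s_\nu^{1-\sigma}$.
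* $F_\lambda$ is conformal within distance $r$ of each $B_i$. So on $B_i$ we have $|\partial_\zeta F_\lambda|\le C/r$ for $|\lambda|\le\frac12$. The function $\lambda\mapsto\log|\partial_\zeta F_\lambda|$ is harmonic and vanishes at $0$. By Harnack's inequality, the Jacobian of $F_\lambda$ on $\bigcup B_i$ is bounded for $|\lambda|\le1/\log t$.

For small real $\lambda>0$, a change of variables gives
$$\int|\nabla(g\circ F_\lambda^{-1})|^2=\int\frac{(1+\lambda^2|\mu|^2)|\nabla g|^2-8\lambda\operatorname{Re}(\mu H)}{1-\lambda^2|\mu|^2}\le\int|\nabla g|^2-\tfrac12\lambda G_o.$$
Put $\lambda_0=t^{-3\sigma}N^{-1/2}$ and extend $g$ to $B_1$ by
$$U(s\omega)=g\big(F_{\lambda_0(1-s)}^{-1}(\omega)\big).$$
The potential energy of $U$ is $O(N)$, because $W(g)$ is supported in $\bigcup B_i$. By (11) and $s_\nu^{2-2\sigma}\le t^{2\sigma}(s_\nu^2+t^{-2})$, its radial energy is at most
$$C\lambda_0^2\int s_\nu^{2-2\sigma}|\nabla g|^2\lesssim\lambda_0^2t^{2\sigma}Z.$$
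Comparing with (6), we get
$$\lambda_0G_o\lesssim N+\lambda_0^2t^{2\sigma}(G_o+N^2\log t).$$
Hence $G_o\lesssim t^{3\sigma}N^{3/2}$. Together with (8), this gives $N\lesssim t^{6\sigma}$ and $Z\lesssim t^{13\sigma}$. Taking $\sigma=10^{-4}$ proves the first assertion.

By (10), every $p_j$ is within $o(1)$ of $\nu$, and every $n_j$ is within $o(1)$ of $-\nu$. These points are zeros of $g$. If all zeros lie in two small antipodal caps, then one cap contains all the $p_j$ and the other contains all the $n_j$. The degree on the equator is therefore $\pm k$. ∎

### 3.3 There is only one line

The energy of $k$ minimizing lines grows in $t$ at rate $2\pi k$. We show that conservation of stress forces the rate $2\pi k^2$.

**Proposition 9.** $\liminf_{t\to\infty}N(t)\le2\pi$.

*Proof.* **Choice of scales.** Since $\Theta\lesssim t^2$, there are arbitrarily large $\tau$ with $\Theta(3\tau)\le10\,\Theta(\tau)$. On $[\tau,2\tau]$, $N$ is then comparable to $N_0=N(\tau)$. By (F1),
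$$e^{-t}\int_{B_{e^t}}W\lesssim\Theta(t+1)-\Theta(t).\tag{12}$$
So $\int_\tau^{2\tau}\Gamma\lesssim N_0\tau$. Let $\ell=\tau^{1/20}$, and choose $I=[a,a+5\ell]\subset[\tau,2\tau]$ with $\int_I\Gamma\lesssim N_0\ell$. Then choose
$$t_1\in[a+\ell,a+2\ell],\qquad t_2\in[a+3\ell,a+4\ell]$$
with $\Gamma(t_i)\lesssim N_0$. Proposition 8 applies at $t_1$ and $t_2$. It gives $N_0\lesssim\tau^{1/100}$ and integers $k_1,k_2$. Take the axis $\nu$ found at $t_1$ as the $z$-axis, and write $M=M_\nu$.

**Confinement of $S$.** Let $\tilde M(t)=\int_{\partial B_R}s_\nu^2\,T(e_r,e_r)$, so that $0\le M-\tilde M\le\Gamma$. Testing $\operatorname{div}T=0$ with $s_\nu^2e_r$ gives
$$\frac{d\tilde M}{dt}=\int_{\partial B_R}\Big(s_\nu^2(2W+|u_r|^2)+R\,T(e_r,\nabla s_\nu^2)\Big)=O\big(\Gamma+\sqrt{\Gamma M}\big).$$
Integrating from $t_1$ and using Cauchy–Schwarz, we find $\sup_I|\tilde M|\lesssim\tau^{1/100}+N_0\ell^2$. Thus the integral of $M$ over any subinterval of $I$ of length $2$ is $O(\tau^{0.11})$.

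Let $\alpha=\tau^{-1/4}$. Suppose that $y\in S$ has $|x|\ge\alpha|y|$ and $a+1\le\log|y|\le a+5\ell-1$. By (F2) on $B_{\alpha|y|/2}(y)$, one of these integrals is at least $c\alpha^3\tau=c\tau^{1/4}$, which is a contradiction. So in this range of radii, $S\subset\{|x|\le\alpha|y|\}$.

The degree $\kappa$ on the equators is therefore constant in this range, and $k_1=k_2=|\kappa|$. Hence
$$\Theta(t_2)-\Theta(t_1)=2\pi|\kappa|(t_2-t_1)+o(\ell).\tag{13}$$

**The stress across the plane $z=0$.** Let $y=(x,0)$ with $t_1\le\log|x|\le t_2$. Apply Lemma 6 with $\Lambda=e^{\ell/2}|x|$. By (12), $|S\cap B_s|\lesssim N_0\ell s$ in the above range of radii. By (3), the ball $B_{e^{a+1}}$ and the last two terms of the lemma contribute $O(\tau^2e^{-\ell/2}/|x|)$. Thus
$$|x|\,|\nabla\varphi-\kappa\nabla\theta|\lesssim\alpha N_0\ell\le\tau^{-1/6}.$$
Since $|\kappa|\lesssim\tau^{1/100}$, Lemma 5 gives $T_{33}=(\kappa^2+o(1))/(2|x|^2)$. So $J(t)=2\int_{B_R\cap\{z=0\}}T_{33}$ satisfies
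$$J(t_2)-J(t_1)=2\pi\kappa^2(t_2-t_1)+o(\ell).\tag{14}$$

The divergence theorem in the two half-balls gives
$$J(t)=\int_{\partial B_R}\operatorname{sgn}(z)\,T(e_r,e_3).$$
The eigenvalues of $T$ lie in $[-e(u),e(u)]$, so $J\le\Theta+\Gamma$. Splitting $e_3$ into radial and tangential parts gives $J\ge\Theta-C(M+\Gamma)$. Use the first bound at $t_2$ and the second at $t_1$. Then (13) and (14) give $\kappa^2\le|\kappa|+o(1)$.

Hence $k_1\le1$, and $N(t_1)\le2\pi+o(1)$. ∎

Since $\omega_1=2$, every nonconstant minimizer in $\mathbb R^3$ satisfies (1).

## 4. Proof of Theorem 3

### 4.1 Flatness at all large scales

Choose $\delta_n<\frac12$ small. Consider a nonzero limit $\mu$ in (F3), defined on $\mathbb R^n$, with $\mu(B_s)\le(1+2\delta_n)\omega_ms^m$ for all large $s$. Its diffuse part $F$ is subharmonic, so it vanishes. By Allard's theorem [A] on arbitrarily large balls, $\operatorname{spt}\mathbf V$ is a plane. By the constancy theorem and the density gap, *$\mu$ is a plane of multiplicity one*.

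Let $\vartheta(p,r)=\Theta(p,r)/(\pi\omega_m\log r)$.

**Lemma 10.** *For $0<\delta\le\delta_n$ there is $r_*$ with the following property. If $u$ is a solution on $B_R(p)$ with $\vartheta(p,R)\le1+\delta$, then $\vartheta(p,r)\le1+2\delta$ for $r_*\le r\le R$.*

*Proof.* Otherwise there are counterexamples for which the last radius $r_k<R_k$ with $\vartheta=1+2\delta$ tends to infinity. Monotonicity gives $(1+2\delta)\log r_k\le(1+\delta)\log R_k$, so $R_k/r_k\to\infty$. Rescaling by $r_k$ produces a limit with $\mu(B_s)=(1+2\delta)\omega_ms^m$ for all $s>1$. This is not a plane of multiplicity one. ∎

Now let $u$ be as in Theorem 3. By (1) and Lemma 10, $\vartheta(p,r)\le1+2\delta_n$ for all $p$ and all $r\ge r_*$. So (3) holds and $S\ne\emptyset$. Moreover, (F3) gives the following.

* **(a)** $|S\cap B_r(p)|\lesssim\int_{B_r(p)}W\lesssim r^m$ for all $p$ and $r\ge1$.
* **(b)** Every blow-down with centres $p_k\in S$ and radii $r_k\to\infty$ subconverges to a plane of multiplicity one. The rescaled sets $S$ converge to that plane.

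By (b), for $p\in S$ and $r$ large, $S\cap B_r(p)$ contains the vertices of a uniformly nondegenerate $m$-simplex of size comparable to $r$. Hence:

* **(c)** If $S\cap B_r(p)$ lies within distance $b$ of each of two $m$-planes, the angle between them is $O(b/r)$.

### 4.2 Sub-power height growth

For $p\in S$, let $b(p,r)$ be the least $b$ such that $S\cap\overline B_r(p)$ lies within distance $b$ of an $m$-plane through $p$.

**Proposition 11.** *For each $\sigma\in(0,1)$ there is $K$ such that $b(p,r)\le Kr^\sigma$ for all $p\in S$ and $r>0$.*

*Proof.* We use a blow-up argument in the style of [Si]. If the claim fails, then for every $K\ge1$
$$A_K=\sup_{p,r}r^{-3/2}\big(b(p,r)-Kr^\sigma\big)$$
is positive. It is finite because $b\le r$. Choose $(p,R)$ attaining at least half of $A_K$, and let $K\to\infty$. Then $R\to\infty$.

Put $\varepsilon=1/R$ and $h=b(p,R)/R$. We have $h\ge\varepsilon^{1-\sigma}$, and $h\to0$ by (b). Rescale so that $p=0$, $R=1$ and the optimal plane is $\{x=0\}$. In these units $b(0,1)=h$, and
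$$b(p',s)\le2h\max(s^\sigma,s^{3/2})\quad\text{for all }p'\in S,\ s>0.$$

**Compactness.** Sum (c) over dyadic scales, first upwards from $1$ and then downwards. This gives
$$|x|\lesssim h\langle y\rangle^{3/2}\ \text{ on }S,\qquad|x-x'|\le C_Lh(\varepsilon+|y-y'|)^\sigma\ \text{ on }S\cap B_L.$$
The limit plane in (b) is $\{x=0\}$. So along a subsequence, the sets $\{(x/h,z):(x,z)\in S\cap B_L\}$ converge, for every $L$, to the graph of a function $a:\mathbb R^m\to\mathbb R^2$. This function is locally $C^\sigma$, with $a(0)=0$ and $|a|\lesssim\langle z\rangle^{3/2}$.

We will show that $a$ is harmonic. It is then linear, so $b(0,1)=o(h)$, which is a contradiction.

**The stress at leading order.** The limit of $T/(\pi|\log\varepsilon|)$ is divergence-free and supported in $\{x=0\}$. Testing it with the field $(x,0)$ times a cutoff shows that $T_{11}+T_{22}=|\nabla_zu|^2+2\varepsilon^{-2}W$ is $o(|\log\varepsilon|)$ in $L^1_{\rm loc}$. So, for indices $i,j$ in the $z$-directions,
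$$\frac{T_{ij}}{\pi|\log\varepsilon|}\rightharpoonup\delta_{ij}\,\mathcal H^m\llcorner\{x=0\}.\tag{15}$$

**The stress away from $S$.** Fix $\eta\in C_c^\infty(\mathbb R^m)$ and $\gamma\in(0,1)$. The constants below do not depend on $\gamma$. For $z\in\operatorname{spt}\eta$, put $c=ha(z)$ and $\rho=|x-c|$. For large $K$, every $y'\in S\cap B_{2/h}$ satisfies
$$|x'-c|\le\gamma h+Ch\big(|z'-z|^\sigma+|z'-z|^{3/2}\big)\le2\gamma h+\tfrac1{100}|z'-z|.$$
So for $100\gamma h\le\rho\le2$, the rescaled Lemma 6 applies with the plane $\{x'=c\}$ and $\Lambda=1/h$. The degree $\kappa$ is the same at all these points, and it is bounded by (a). Using (a), dyadic summation and $\varepsilon\log^2\varepsilon=o(h)$, we obtain
$$|\nabla\varphi-\kappa\nabla\theta(x-c)|\lesssim h(\gamma+\rho^\sigma)\rho^{-2}.$$
Let $T^0=\kappa^2(\frac12|\nabla\theta|^2I-\nabla\theta\otimes\nabla\theta)$. By Lemma 5,
$$|T-T^0(x-c)|\lesssim h(\gamma+\rho^\sigma)\rho^{-3}\qquad(100\gamma h\le\rho\le2).\tag{16}$$

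**Harmonicity.** Let $\chi(x)$ be a radial cutoff supported in the unit disc and equal to $1$ for $|x|\le\frac12$. Test $\operatorname{div}T=0$ with
$$X=\chi(x)\big(\eta(z)e_1-x_1\nabla\eta(z)\big).\tag{17}$$
The mixed terms cancel because $T$ is symmetric. This leaves
$$\int\chi\,x_1T_{ij}\partial_{ij}\eta=\int T(\nabla\chi,\ \eta e_1-x_1\nabla\eta).$$
On the right, $T=T^0(x)+O(h)$, and $T^0(x)$ contributes zero by symmetry. So the right side is $O(h)$.

On the left write $x_1=c_1+(x_1-c_1)$. By (15), the first part contributes
$$\pi h|\log\varepsilon|\Big(\int a_1\Delta\eta+o(1)\Big).$$
In the second part, the tube $\rho\le100\gamma h$ contributes $O(\gamma h|\log\varepsilon|)$. Outside the tube, $T^0_{ij}(x-c)=\kappa^2\delta_{ij}/(2\rho^2)$ contributes $O(h)$ by oddness. The error (16) contributes $O(\gamma h|\log\varepsilon|+h)$.

Dividing by $h|\log\varepsilon|$ gives $|\int a_1\Delta\eta|\lesssim\gamma$. Let $\gamma\to0$. The same argument applies to $a_2$. ∎

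### 4.3 Asymptotics

By Proposition 11 and (c), the directions of the optimal planes converge as $r\to\infty$, at rate $r^{\sigma-1}$. The limit does not depend on $p$ or $\sigma$; take it to be $\{x=0\}$. Then
$$|x-x'|\lesssim\langle z-z'\rangle^\sigma\qquad\text{for }y,y'\in S.$$
Every $z$ is within a bounded distance of the projection of $S$. Otherwise (b) would fail at a point of $S$ whose projection is nearest to $z$. Provisionally, let $c(z)$ be the $x$-coordinate of such a nearest point.

Lemma 6 with $\Lambda\to\infty$, together with (a), gives for large $\rho=|x-c(z)|$
$$|\nabla\varphi-\kappa\nabla\theta(x-c(z))|\lesssim\rho^{\sigma-2},$$
with a single integer $\kappa$. Thus $\vartheta(0,R)\to\kappa^2$, and (b) forces $\kappa=\pm1$. After a reflection, $\kappa=1$.

Integrating, $\varphi-\theta(x-c(z))$ converges as $|x|\to\infty$, at rate $\rho^{\sigma-1}$. The limit does not depend on $z$, because $\nabla_z\varphi\to0$. We normalize it to be $0$. With Lemma 5, this proves (2).

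Since $\kappa\ne0$, every slice contains a zero. Fix a smooth function $\beta\ge0$ with $\beta(0)>0$ that vanishes on $[\frac14,\infty)$. Redefine $c$ as the centroid
$$c(z)=\frac{\int x\,\beta(|u|^2)\,dx}{\int\beta(|u|^2)\,dx}.\tag{18}$$
The denominator is bounded below, so $c$ is smooth and Lipschitz. It has moved by a bounded amount, so (2) still holds. ∎

## 5. Rigidity of minimizers

Let $u$ be a minimizer satisfying (2) and (18). For a solution $v$ and a compactly supported $\xi$,
$$\mathcal D_v(\xi):=\int e(v+\xi)-e(v)=\int\tfrac12|\nabla\xi|^2-\tfrac12(1-|v|^2)|\xi|^2+\tfrac14(2v\cdot\xi+|\xi|^2)^2.\tag{19}$$
Let $D=u-v$, and let $\eta$ be a Lipschitz cutoff. Testing $-\Delta D=(1-|v|^2)D-(|u|^2-|v|^2)u$ with $\eta^2D$ gives
$$\mathcal D_v(\eta D)=\int\tfrac12|\nabla\eta|^2|D|^2+\eta^2|D|^2\Big[(\eta-\tfrac32)\,v\cdot D+(\tfrac14\eta^2-\tfrac12)|D|^2\Big].$$
Exchange $u$ and $v$, and add the two identities. Since $\mathcal D_u(-\eta D)\ge0$ by minimality,
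$$\mathcal D_v(\eta D)\le\int|\nabla\eta|^2|D|^2+\tfrac12\eta^2(1-\eta)^2|D|^4.\tag{20}$$

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

### 5.1 Proof of Theorem 1

By Proposition 9 and Theorem 3, $u$ satisfies (2). Take $\sigma=\frac18$. For large $k$, let $p_\pm=(c(\pm k),\pm k)$, and let $\nu_k$ be the direction of $p_+-p_-$. Rotate $V(x-c(-k))$ about $p_-$, through an angle $O(k^{\sigma-1})$, to obtain a straight vortex $v_k$ whose axis contains both points. Put
$$\eta=\zeta\Big(\frac{k-z}{\langle x-c(k)\rangle}\Big)\,\zeta\Big(\frac{k+z}{\langle x-c(-k)\rangle}\Big).$$
The set $\{0<\eta<1\}$ lies in the union of the two regions
$$\mathcal C_\pm=\big\{\langle x-c(\pm k)\rangle\le k\mp z\le2\langle x-c(\pm k)\rangle,\ |z|\le k\big\}.$$
On $\mathcal C_\pm$ put $s=\langle y-p_\pm\rangle$. There $s\lesssim k$, the corresponding factor of $\eta$ has gradient $O(1/s)$, and (2) gives $|u-v_k|\lesssim s^{\sigma-1}$.

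By (F4), $v_k$ is minimizing on each plane orthogonal to $\nu_k$. So (20) gives
$$\int_{\{\eta=1\}}|\partial_{\nu_k}u|^2\lesssim\sum_\pm\int_{\mathcal C_\pm}s^{-2}|u-v_k|^2+|u-v_k|^4.\tag{21}$$
The integrand on the right is $O(s^{-7/2})$, which is integrable in $\mathbb R^3$. The sets $\{\eta=1\}$ exhaust $\mathbb R^3$, and $\nu_k\to e_3$. Hence $\partial_zu\in L^2(\mathbb R^3)$.

Every limit of the translates $u(p_\pm+\cdot)$ is therefore independent of $z$. By (2) it has degree one and finite potential energy. By (F4), (2) and (18), it equals $V$.

Thus $(u-v_k)(p_\pm+\cdot)\to0$ locally uniformly. By dominated convergence, the right side of (21) tends to $0$. So $\partial_zu\equiv0$, and $u$ is a straight vortex by (F4). ∎

### 5.2 Proof of Theorem 2

We use the coercivity theorem of Gravejat, Pacherie and Smets [GPS, Propositions 1 and 2, Theorem 1]. For planar maps, put
$$d(w,V)=\Big(\int|\nabla((w-V)\bar V)|^2+(1-|V|^2)|\nabla(w-V)|^2\Big)^{1/2}+\big\||w|^2-|V|^2\big\|_2.$$
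On maps with $d(w,V)<\infty$, the renormalized energy $\mathcal E(w)=\lim_r\int_{B_r}(e(w)-e(V))$ is translation invariant and nonnegative. It vanishes only on the maps $e^{i\alpha}V(\cdot-b)$. If $d_*=\inf_{\alpha,b}d(e^{-i\alpha}w(\cdot+b),V)$ is small enough, then $d_*^2\lesssim\mathcal E(w)$.

**Notation.** On the slice at $z$, let $V_c=V(\cdot-c(z))$. The quantities $j(V_c)$ and $T(V_c)$ are computed with $c$ frozen. Define
$$P_\alpha=|\nabla_x(e^{-i\alpha}u-V_c)|+\frac{|e^{-i\alpha}u-V_c|}{\langle\rho\rangle}+\big||u|^2-|V_c|^2\big|+|\nabla_zu|,$$
$$\delta_r(z)=\min_\alpha\|P_\alpha\|_{L^2_x(\rho<r)}.$$
By (2), $\delta_r$ is bounded, and it increases with $r$. Fix a large $r_0$; *dyadic* will mean $r=2^kr_0$ with $k\ge0$. By (18), $|\nabla c|\lesssim\delta_{r_0}$.

For a function $F$ on $\mathbb R^m$, let $[F]_r(z_0)$ be its root mean square over $B_r(z_0)$, and let $\|F\|_L=\sup[F]_L$. This norm is translation invariant. By Fubini's theorem and covering,
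$$\big\|[F]_r\big\|_L\asymp\|F\|_{\max(r,L)}\lesssim\|F\|_L.$$
For large $L$, define the finite quantities
$$\lambda=\lambda(L)=\sup_{r\ge L}\|\delta_r\|_r,\qquad A=\sup_{h\ne0}|h|^{-1/4}\|c(\cdot+h)-c\|_L.$$
We will show that $\lambda=0$. The constants below do not depend on $L$, and $\sigma$ is small.

For $\rho\ge r_0/2$, write $\varphi=\theta(x-c(z))+\psi$ with $\psi=O(\rho^{\sigma-1})$. Extend $\psi$ to all $x$ by cutting it off, across $r_0/2<\rho<r_0$, to its mean on that annulus. For dyadic $r$, put
$$H_r(z)^2=\int_{r<\rho<2r}\big(r^2|j(u)-j(V_c)|^2+\psi^2\big)\,dx.$$

**Step 1: the far field.** We claim that
$$\|H_r\|_{\max(r,L)}\lesssim r^{1/4}(A+\lambda).\tag{22}$$
Fix $z_0$. Let $\bar u(x,z)=V(x-c(z))$, $v=V(x-c(z_0))$ and $s(z)=|c(z)-c(z_0)|$. Then
$$j(u)-j(v)=d\Phi+Y_1+Y_2,$$
where
$$\Phi=\psi+v\times\bar u,\qquad Y_1=(\bar u-v)\times(d\bar u+dv),\qquad Y_2=j(u)-j(\bar u)-d\psi.$$

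The asymptotics of $V$ give $|Y_1|\lesssim s(1+s)\rho^{-3}$ for $\rho\ge2(1+s)$. Everywhere, $|Y_1|\lesssim\min(1,s)(|d\bar u|+|dv|)$. So $\int|Y_1|\,dx\lesssim s$.

For $\rho\ge r_0$,
$$Y_2=(|u|^2-|V_c|^2)\,d[\theta(x-c(z))]+(|u|^2-1)\,d\psi.$$
Before the cutoff, $|d\psi|\lesssim P_\alpha+|\nabla c|/\rho$ for every $\alpha$. Using Poincaré's inequality for the cutoff, we get $\|\langle\rho\rangle Y_2\|_{L^2_x(\rho<r)}\lesssim\delta_r$ for $r\ge r_0$.

Both $j(u)$ and $j(v)$ are divergence-free, so $-\Delta\Phi=\operatorname{div}(Y_1+Y_2)$. The averages of $|\Phi|$ over large balls tend to $0$. Hence $\Phi=\nabla\mathcal G*(Y_1+Y_2)$.

We estimate $\Phi$ and $d\Phi$ on $\{r/2<|x-c(z_0)|<3r,\ |z-z_0|<r\}$. For the source in a slightly larger region, use the $L^2$ bound for singular integrals. For the rest, use the kernel bounds and the $L^1_x$ estimates above. In this region $j(v)-j(V_c)=O(s/r^2)$ and $\Phi-\psi=O(s/r)$. We obtain
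$$[H_r]_r(z_0)\lesssim\sum_{r'\ge r\ \text{dyadic}}\frac r{r'}\Big([s]_{r'}(z_0)+\sqrt{\log r'}\,[\delta_{4r'}]_{r'}(z_0)\Big).$$
Take $\|\cdot\|_L$ in $z_0$. The bracket has norm $O(r'^{1/4}(A+\lambda))$, which proves (22).

**Step 2: the centre.** We claim that
$$A\lesssim\lambda.\tag{23}$$
Everywhere $|T(u)-T(V_c)|\lesssim P_\alpha/\langle\rho\rangle$. For $\rho\ge r_0$ we have $\nabla u\otimes\nabla u=\nabla|u|\otimes\nabla|u|+|u|^{-2}j(u)\otimes j(u)$, so (2) gives
$$|T(u)-T(V_c)|\lesssim\rho^{-1}|j(u)-j(V_c)|+\rho^{\sigma-2}P_\alpha.$$

Fix $z_0$ and translate in $x$ so that $c(z_0)=0$. Let $\eta_\ell$ be a radial mollifier on $\mathbb R^m$, supported in $B_\ell$, with $\ell$ large. Use the field (17) built from $\chi(x/\ell)$ and $\eta_\ell(z-z_0)$. Its symmetric gradient is $O(|x|\ell^{-m-2})$, and $|x|\le\rho+C\ell^\sigma$ on its support.

The $x$-block of $T(V_c)$ is divergence-free in $x$, its mixed block is zero, and its $z$-block is $e(V_c)I$. Moreover,
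$$\int\chi(x/\ell)\,x\,e(V_c)\,dx=\pi c\log\ell+O(|c|).$$
So $\int T(u):\nabla X=0$ yields
$$\log\ell\;|\ell^2\Delta\eta_\ell*c|(z_0)\lesssim\Big[\,|c-c(z_0)|+\sum_{r\le2\ell\ \text{dyadic}}H_r+\ell^{2\sigma}\delta_{2\ell}\Big]_\ell(z_0).$$
By (22), for large $\ell$,
$$\ell^{-1/4}\|\ell^2\Delta\eta_\ell*c\|_L\lesssim\frac{A+\lambda}{\log\ell}.$$
For every $\ell>0$, the left side is also at most $C\ell^{3/4}\|\nabla c\|_L\lesssim\ell^{3/4}\lambda$.

The supremum over $\ell$ of the left side controls $A$. To see this, take a Littlewood–Paley decomposition whose multiplier is supported where $\hat\eta_1\ne0$. The piece of $c$ at scale $\ell$ is then the convolution of $\ell^2\Delta\eta_\ell*c$ with a fixed Schwartz kernel at scale $\ell$. Since $c$ grows sublinearly, $c(\cdot+h)-c$ is the sum of the differences of these pieces. Finally, $\sum_{\ell\in2^{\mathbb Z}}\min(1,|h|/\ell)\,\ell^{1/4}\lesssim|h|^{1/4}$.

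Thus $A\le C(A+\lambda)/\log\ell_0+C\ell_0\lambda$ for every large $\ell_0$. Fixing $\ell_0$ large proves (23).

**Step 3: minimality.** Fix $z_0$, let $c_0$ be the mean of $c$ over $B_L(z_0)$, and let $v=V(x-c_0)$. Apply (20) with
$$\eta=\zeta\Big(\frac{\Lambda L-|z-z_0|}{\langle x-c_0\rangle}\Big),\qquad\Lambda\in[10,11].$$
A given point lies in $\{0<\eta<1\}$ only for a set of $\Lambda$ of measure $O(\langle x-c_0\rangle/L)$. On the support of $\eta$,
$$|\nabla\eta|\lesssim\langle x-c_0\rangle^{-1},\qquad|D|\lesssim L^\sigma\langle x-c_0\rangle^{-1},\qquad\langle\rho\rangle\lesssim L^\sigma\langle x-c_0\rangle.$$
So for some $\Lambda$,
$$\mathcal D_v(\eta D)\lesssim L^{3\sigma-1}\int_{|z-z_0|<11L}\int_{\rho<12L}\frac{|u-v|^2}{\langle\rho\rangle}\,dx\,dz.$$

We bound the inner integral in three parts.

* First, $\int|V_c-v|^2\langle\rho\rangle^{-1}dx\lesssim|c-c_0|^2$.
* For $\rho\ge r_0$, we have $|u-V_c|\lesssim|\psi|+\big||u|^2-|V_c|^2\big|$.
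* On the annulus $r_0<\rho<2r_0$, this bound shows that the optimal phase in $\delta_{12L}$ satisfies $|e^{i\alpha}-1|\lesssim\delta_{12L}+H_{r_0}$. That controls the region $\rho<r_0$.

The inner integral is therefore at most a constant times
$$|c-c_0|^2+\delta_{12L}^2+\sum_{r\le12L\ \text{dyadic}}H_r^2/r.$$
By (22) and (23), its average in $z$ is $O(L^{1/2}\lambda^2)$. Writing $w=v+\eta D$, we conclude that
$$\int\Big(\mathcal E(w(\cdot,z))+\tfrac12\int|\nabla_zw|^2dx\Big)dz=\mathcal D_v(\eta D)\lesssim L^{m-\frac12+3\sigma}\lambda^2.\tag{24}$$

**Step 4: coercivity.** For $|z-z_0|\le L$ we have $w=u$ on $\{\rho<2L\}$. We claim that for such $z$,
$$\delta_L(z)^2\lesssim\log^2L\,\Big(\mathcal E(w(\cdot,z))+\int|\nabla_zw|^2dx\Big).\tag{25}$$
Since $\delta_L$ is bounded, we may assume that $\mathcal E(w(\cdot,z))$ is small.

The recentred slices $\tilde w=w(c(z)+\cdot,z)$ are bounded in $C^2$. Uniformly in $L$ and $z$, they satisfy
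$$|\tilde w-V|\lesssim\langle x\rangle^{\sigma-1},\qquad|\nabla(\tilde w-V)|+\big|1-|\tilde w|^2\big|\lesssim\langle x\rangle^{2\sigma-2}.$$
Under these bounds $\mathcal E$ is given by the right side of (19). By dominated convergence, the family is precompact for $d$, and $\mathcal E$ is continuous on its closure. So if $\mathcal E$ is small, then $d_*$ is small.

By [GPS], there are then $\alpha$ and $b$ such that $\xi=e^{-i\alpha}w(\cdot+b,z)-V$ satisfies $d(V+\xi,V)^2\lesssim\mathcal E$. Since $|\xi||\nabla V|\le|\nabla(\xi\bar V)|+|\nabla\xi|$, this controls $\|\xi\|_{H^1(B_2)}$. The planar Hardy inequality for $\xi\bar V$ then gives
$$\int_{B_{2L}}|\nabla\xi|^2+\frac{|\xi|^2}{\langle x\rangle^2}\lesssim\mathcal E\log^2L.$$
By (18) and the $L^2$ bound on $|V+\xi|^2-|V|^2$, we have $|b-c(z)|^2\lesssim\mathcal E$. So we may replace $b$ by $c(z)$, and (25) follows.

By (24) and (25), $\|\delta_L\|_L^2\le CL^{-1/4}\lambda(L)^2$ for all large $L$. Since $\lambda$ is nonincreasing, taking the supremum over larger radii gives $\lambda(L)^2\le CL^{-1/4}\lambda(L)^2$. So $\lambda(L)=0$ for large $L$. Hence $\nabla_zu\equiv0$, and $u$ is a straight vortex by (F4). ∎

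### 5.3 Proof of Corollary 4

Suppose the conclusion fails along a sequence with $R/\varepsilon\to\infty$. By (F1), the rescaled maps subconverge in $C^2_{\rm loc}$, and the limit is an entire minimizer. If it is constant, it is unimodular, since $0$ is not a minimizer. If it is nonconstant and $n=3$, it is a straight vortex by Theorem 1. In the general case, Lemma 10 with $\delta=\delta_n/3$ shows that the limit satisfies (1), and Theorem 2 applies. Each case is a contradiction. ∎

## References

* [AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).
* [A] W. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).
* [BBO] F. Bethuel, H. Brezis, G. Orlandi, *Asymptotics for the Ginzburg–Landau equation in arbitrary dimensions*, J. Funct. Anal. 186 (2001).
* [BBM] J. Bourgain, H. Brezis, P. Mironescu, *$H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg–Landau equation*, Publ. Math. IHÉS 99 (2004).
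* [BCL] H. Brezis, J.-M. Coron, E. Lieb, *Harmonic maps with defects*, Comm. Math. Phys. 107 (1986).
* [CP] M. Caselli, N. Picenni, *Saddle solution to the complex Ginzburg–Landau system in three dimensions*, arXiv:2509.13935.
* [DDMR] J. Dávila, M. del Pino, M. Medina, R. Rodiac, *Interacting helical vortex filaments in the three-dimensional Ginzburg–Landau equation*, J. Eur. Math. Soc. 24 (2022).
* [DHP] G. De Philippis, A. Halavati, A. Pigati, *Decay of excess for the abelian Higgs model*, arXiv:2405.13953.
* [DS] M. Dos Santos, *Study of a 3D Ginzburg–Landau functional with a discontinuous pinning term*, arXiv:1103.3924.
* [ES] C. Earle, A. Schatz, *Teichmüller theory for surfaces with boundary*, J. Differential Geom. 4 (1970).
* [F] A. Farina, *On the classification of entire local minimizers of the Ginzburg–Landau equation*, Contemp. Math., AMS (2013).
* [GPS] P. Gravejat, E. Pacherie, D. Smets, *On the stability of the Ginzburg–Landau vortex*, Proc. London Math. Soc. (2022); arXiv:2106.02511.
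* [HKL] R. Hardt, D. Kinderlehrer, F.-H. Lin, *Stable defects of minimizers of constrained variational principles*, Ann. Inst. H. Poincaré Anal. Non Linéaire 5 (1988).
* [J] R. Jerrard, *Lower bounds for generalized Ginzburg–Landau functionals*, SIAM J. Math. Anal. 30 (1999).
* [LV] O. Lehto, K. Virtanen, *Quasiconformal Mappings in the Plane*, Springer, 1973.
* [LR1] F.-H. Lin, T. Rivière, *Complex Ginzburg–Landau equations in high dimensions and codimension two area minimizing currents*, J. Eur. Math. Soc. 1 (1999).
* [LR2] F.-H. Lin, T. Rivière, *A quantization property for static Ginzburg–Landau vortices*, Comm. Pure Appl. Math. 54 (2001).
* [LZ] Y. Liu, L. Zhao, *Stable solutions of the Ginzburg–Landau equation*, arXiv:2612.09577.
* [M] P. Mironescu, *Les minimiseurs locaux pour l'équation de Ginzburg–Landau sont à symétrie radiale*, C. R. Acad. Sci. Paris 323 (1996).
* [PS] A. Pigati, D. Stern, *Quantization and non-quantization of energy for higher-dimensional Ginzburg–Landau vortices*, Ars Inven. Anal. (2023), Paper No. 3.
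* [S1] E. Sandier, *Lower bounds for the energy of unit vector fields and applications*, J. Funct. Anal. 152 (1998).
* [S2] E. Sandier, *Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$*, Proc. Roy. Soc. Edinburgh A 128 (1998).
* [S3] E. Sandier, *Ginzburg–Landau minimizers from $\mathbb R^{n+1}$ to $\mathbb R^n$ and minimal connections*, Indiana Univ. Math. J. 50 (2001).
* [SS] E. Sandier, I. Shafrir, *Small energy Ginzburg–Landau minimizers in $\mathbb R^3$*, J. Funct. Anal. 272 (2017); arXiv:1612.00821.
* [Sav] O. Savin, *Regularity of flat level sets in phase transitions*, Ann. of Math. 169 (2009).
* [Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).
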